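\documentclass[aps,pre,onecolumn,showpacs]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title{POISSON LEVEL STATISTICS IN THE HEAVY QUARKONIA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The high-energy spectrum of the Schr\"odinger equation with the potential $-Z/r+\lambda r^k+U(r)$ is studied.
For almost every smooth correction $U$ of order $r^\mu$, $k/2-1<\mu<k$, the levels of all orbital momenta taken together are proved to have Poisson statistics, with spacing distribution $e^{-S}$, simultaneously for all quark masses and couplings.
For linear confinement $U$ may be arbitrarily small and vanish at infinity.
At fixed orbital momentum the unfolded spectrum is asymptotically equidistant.
\end{abstract}
\pacs{05.45.Mt; 03.65.Sq; 12.39.Pn}
\maketitle

\section{Introduction}

The statistical description of energy levels began in nuclear physics, where Wigner, Dyson and Mehta modelled complex spectra by random matrices \cite{Guhr}. It was later linked to classical dynamics by two conjectures. According to Bohigas, Giannoni and Schmit \cite{BGS}, a chaotic system with time-reversal symmetry has the level fluctuations of the Gaussian orthogonal ensemble (GOE). According to Berry and Tabor \cite{BT}, the levels of a generic integrable system with at least two degrees of freedom form a Poisson process, so that their spacing distribution is $e^{-S}$.

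Rigorous results on the second conjecture mostly concern the pair correlation. It was shown to be Poissonian for almost all flat two-dimensional tori \cite{Sarnak}, for Diophantine tori and flux lines \cite{EMM,Marklof}, and, along sparse sequences of energies, for the phase shifts of certain surfaces of revolution \cite{ZZ}. Correlations up to order $d/2$ are known for almost all $d$-dimensional tori \cite{VdK}. Recently the pair correlation was obtained for three-dimensional boxes \cite{KMW} and for the three-particle Sutherland model \cite{Lutsko}. Finitely many correlation functions do not determine the spacing distribution, and Ref.~\cite{KMW} records that no complete proof of the conjecture is known for any example. The full Poisson law was established by Sinai, Major and Minami \cite{Sinai,Major,Minami00} for a model problem, the counting of lattice points near a random curve. Their curves are not twice differentiable, however, and are not known to come from a quantum Hamiltonian (see the review \cite{MarklofRev}).

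Heavy quarkonia are commonly described by a Coulomb plus confining potential \cite{Eichten,QR}. Level repulsion has been reported in measured hadron spectra \cite{Pasc,Munoz} and in a model of charmonium with color screening \cite{Gu}. Matrasulov, Khanna and Salomov \cite{MKS} computed variational levels of the potential $-Z/r+\lambda r^k$, $k=1,2$, at fixed orbital momentum. From histograms they inferred GOE statistics at small $\lambda$ and Poisson statistics at large $\lambda$, with different transition points for charmonium and bottomonium.

In this work we determine the limiting spacing distribution for such potentials, allowing for a smooth subleading central correction $U(r)$. Our main result is that for almost every $U$ the spectrum formed by all orbital momenta converges to the Poisson process, with no exceptional value of the quark mass, $Z$ or $\lambda$. To our knowledge this is the first proof of the Berry--Tabor spacing law for a generic class of integrable Schr\"odinger operators. Some condition of genericity is needed, since the law fails for $k=2$, $U=0$. We also show that at fixed orbital momentum, which is the setting of Ref.~\cite{MKS}, the limit is neither GOE nor Poisson.

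The idea of randomizing the system follows Refs.~\cite{Sinai,Major}. The use of a one-level and a two-level estimate follows Minami's treatment of the Anderson model \cite{Minami96}, averaging over two parameters appears in Refs.~\cite{Sarnak,ZZ}, and Poisson approximation by successive conditioning is classical \cite{Freedman}. The new step is to order the orbital momenta by their outer turning points. The potential beyond a turning point does not enter the radial action. If the potential is revealed from the origin outwards, the orbital momenta therefore receive fresh random phases one group after another.

In section II we derive quantization rules, one of which has an error smaller than the mean spacing of the whole spectrum. In section III the statistical results are stated and proved. Section IV contains the conclusions and the limits of the results.

\section{Schr\"odinger equation for highly excited quarkonium}

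We consider the equation
\be
\Big(-\frac{1}{2\bar M}\triangle-\frac{Z}{r}+\lambda r^k+U(r)\Big)\Psi=E\Psi ,
\label{sch}
\ee
where $\bar M>0$ is the reduced mass, $Z=\frac43\alpha_s\ge0$, $\lambda>0$, and $k>0$ is fixed. The correction $U$ belongs to the Fr\'echet space ${\cal U}^\mu$ of smooth real functions on $[0,\infty)$ with
$$
\sup_r\,(1+r)^{m-\mu}|U^{(m)}(r)|<\infty,\qquad m=0,1,2,\dots
$$
We always assume $\mu<k$. The levels are denoted by $E_{nl}$, where $n$ is the number of radial nodes. The levels with a given $l$ form a \emph{channel}. The degeneracy $2l+1$ is removed, so each pair $(n,l)$ is counted once.

All estimates are uniform for $(\bar M,Z,\lambda)$ in a compact set and $U$ in a bounded subset of ${\cal U}^\mu$. We write $C,c$ for positive constants, and $a\asymp b$ if $c\le a/b\le C$.

For a large reference energy $E$ put
\be
\rho=(E/\lambda)^{1/k},\qquad h=(2\bar ME\rho^2)^{-1/2},\qquad L=h(l+\tfrac12).
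\label{scale}
\ee
With $r=\rho y$, the radial equation for a level $eE$ becomes
\be
-h^2u''+\Big[\frac{L^2-h^2/4}{y^2}+y^k+v(y)\Big]u=eu,
\qquad v(y)=\frac1E\Big[U(\rho y)-\frac{Z}{\rho y}\Big].
\label{rad}
\ee
Since $\mu<k$, there is a $\kappa\in(0,\frac14]$ such that
\be
|v(y)|\le Ch/y+Ch^{2\kappa}(1+y^k),
\label{vb}
\ee
and $v$ and each of its derivatives are $O(h^{2\kappa})$ on compact subsets of $(0,\infty)$. Define
$$
q_0(y)=1-y^k-L^2/y^2,\qquad q(y)=q_0(y)-v(y),
$$
\be
I_0(L)=\frac1\pi\int q_0^{1/2}dy,\qquad
T(L)=\frac1{2\pi}\int q_0^{-1/2}dy,\qquad
I(L)=\frac1\pi\int q^{1/2}dy .
\label{act}
\ee
Each integral is taken over the region where the radicand is positive.

Let $L_*^2=\max(y^2-y^{k+2})$. For $0<L<L_*$ the function $q_0$ has two simple zeros $y_-(L)<y_+(L)$, while $I_0=T=0$ for $L\ge L_*$. In the variable $z=y^2$ we have $4\pi T=\int(z-z^{1+k/2}-L^2)^{-1/2}dz$. This radicand is concave, has maximum $L_*^2-L^2$, and is positive on an interval of length $O((L_*^2-L^2)^{1/2})$. Hence $T$ is bounded. Integrating first over $L$ gives
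\be
\int_0^\infty I_0\,dL=\frac{k}{8(k+2)},\qquad \int_0^\infty T\,dL=\frac18 .
\label{ints}
\ee

We first count the levels. The number of levels of channel $l$ below $E$ is, uniformly in $l$,
\be
N_l(E)=I_0(L)/h+O(h^{\kappa-1}).
\label{count}
\ee
To see this, cut $(0,2)$ into intervals of length about $h^{1/2}$ and use Dirichlet--Neumann bracketing \cite{RS}. The half-line $y>2$ contributes nothing, by (\ref{vb}). On the first interval, $Ch/y\le h^2/(8y^2)+2C^2$ and Hardy's inequality bound the operator below by $-\frac12h^2\partial_y^2-C'$, so it contributes $O(h^{-1/2})$ levels. On the remaining intervals the potential in (\ref{rad}) is $1-q_0+O(h^{2\kappa})$. The bracketing bounds are then the upper and lower Riemann sums for $I_0/h$, up to $O(h^{\kappa-1})+O(h^{-1/2})$. The integrand is unimodal and at most one, so these sums differ from $I_0/h$ by $O(h^{-1/2})$. This proves (\ref{count}).

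When $L$ exceeds a certain constant, the potential in (\ref{rad}) is everywhere larger than one and $N_l=0$. Summing (\ref{count}) over the other $O(1/h)$ channels, we find that the total staircase function $N(E)$ is asymptotic to
\be
N_{av}(E)=\frac{k}{8(k+2)h^2}=\frac{k\bar M}{4(k+2)}\,\lambda^{-2/k}E^{1+2/k}.
\label{weyl}
\ee
We use $x=N_{av}(E)$ as the energy variable, with $N_{av}=0$ for $E\le0$, and call $N_{av}(E_{nl})$ the unfolded levels. At fixed $l$ one has $E\,\partial_E(I_0/h)=T/h$ and $E\,dx/dE=1/(8h^2)$. Thus the number of unfolded levels of channel $l$ in an interval $J\subset[X/2,3X]$ is
\be
\int_J 8hT(L)\,dx+O(h^{\kappa-1}),\qquad h\asymp X^{-1/2}.
\label{dens}
\ee

Next we locate individual levels. Fix $\eta>0$ and $s>0$, and let $\eta\le L\le L_*-\eta$. We shall find a bounded function $\beta(L)$, independent of $v$, such that the numbers
\be
t_m=\frac{(m+\frac12)h-I(L)+h^2\beta(L)}{8h^2T(L)},\qquad m\in\mathbb Z,
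\label{rule}
\ee
have the following two properties, uniformly as $h\to0$.

(i) The channel has at most one unfolded level in $[x-s,x+s]$. If there is one, it equals $x+t_m+o(1)$ for some $m$.

(ii) If $|t_m|\le s$, the channel has an unfolded level at $x+t_m+o(1)$.

This is the second-order Bohr--Sommerfeld rule. We need it uniformly in $v$, so we derive it by comparison with the oscillator \cite{MG,Olver75}. Take a fixed compact interval of $y>0$ containing all the classically allowed regions in its interior. Put $\alpha^2=2I(L)$ and define on this interval an increasing function $\zeta(y)$ by
$$
\zeta'^2(\alpha^2-\zeta^2)=q(y),
$$
with the two zeros of $q$ mapped to $\mp\alpha$. At a simple zero the signed $2/3$ power of $\int|q|^{1/2}dy$ is a smooth coordinate. Therefore $\zeta$ is smooth, $\zeta'>0$, and $\zeta$ depends continuously on $q$ in the $C^\infty$ topology. The substitution $u=\zeta'^{-1/2}w(\zeta)$ turns (\ref{rad}) into
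\be
(-h^2\partial_\zeta^2+\zeta^2-\alpha^2)w+h^2\psi w=(e-1)\sigma w,
\label{osc}
\ee
$$
\sigma=\zeta'^{-2},\qquad
\psi=-\zeta'^{-3/2}(\zeta'^{-1/2})''-\frac{1}{4y^2\zeta'^2},\qquad |u|^2dy=\sigma|w|^2d\zeta .
$$
The functions $\sigma$ and $\psi$ are bounded and tend uniformly to their values at $v=0$.

Suppose that $u$ is a normalized eigenfunction with $e-1=O(h^2)$. By Agmon's estimate \cite{DS}, $u$ and $u'$ are exponentially small in norm at any fixed distance from the allowed region. After a smooth cutoff, (\ref{osc}) therefore holds on the whole $\zeta$ axis up to an exponentially small error. The oscillator has normalized eigenfunctions $w_m$ with eigenvalues $(2m+1)h$, which are $2h$ apart, and the other terms of (\ref{osc}) are $O(h^2)$. It follows that $(2m+1)h-\alpha^2=O(h^2)$ for a unique $m$, and that $w=aw_m+O(h)$ in norm with $|a|\asymp1$. Two orthogonal eigenfunctions cannot both have this form, which proves the uniqueness in (i).

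The scalar product of (\ref{osc}) with $w_m$ now gives
$$
(2m+1)h-2I+h^2\langle w_m|\psi|w_m\rangle=(e-1)\langle w_m|\sigma|w_m\rangle+O(h^3).
$$
The densities $w_m^2$ converge weakly to the classical density $\pi^{-1}(\alpha^2-\zeta^2)^{-1/2}$. The classical average of $\sigma$ is $\pi^{-1}\int q^{-1/2}dy=2T+o(1)$. Define $2\beta(L)$ as the classical average of $\psi$ at $v=0$. The unfolded level is $x+(e-1)/(8h^2)+o(1)$, and (i) follows.

Conversely, if $|t_m|\le s$, then $(2m+1)h-\alpha^2=O(h^2)$. After a cutoff, $\zeta'^{-1/2}w_m(\zeta)$ solves (\ref{rad}) at $e=1$ with a relative error $O(h^2)$ in norm. Hence there is an eigenvalue $e=1+O(h^2)$. The preceding argument applies to it with the same $m$ and gives (ii).

Finally, let $l$ be fixed. Then the usual WKB rule \cite{QR} holds:
\be
\Phi(E_{nl})=n+\frac l2+\frac34+o(1),\qquad
\Phi(E)=\frac1{\pi h}\int(1-y^k-v)^{1/2}dy .
\label{fixed}
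\ee
Indeed, fix a large $\Lambda$. For $t=y/h\le\Lambda$ the regular solution of (\ref{rad}) at $e=1$, suitably normalized, converges with its derivative to $tj_l(t)$, whose phase at $t=\Lambda$ is $\Lambda-l\pi/2+O(1/\Lambda)$. On $\Lambda h\le y\le\frac12$ the function $1-y^k-v$ is $\asymp1$, and its first two derivatives are $O(y^{-1})$ and $O(y^{-2})$. The Liouville--Green approximation there has error $O(h\int y^{-2}dy)=O(1/\Lambda)$, the centrifugal term included. On $y\ge\frac12$ the decaying solution has an Airy approximation with error $O(h)$, which supplies the phase $\pi/4$. These error bounds, for the solutions and their derivatives, are those of Ref.~\cite{Olver}, chapters 6 and 11. Matching phases and counting nodes gives (\ref{fixed}) with an error $O(1/\Lambda)+o(1)$, and $\Lambda$ is arbitrary.

\section{Spectral statistics}

Let $x_1\le x_2\le\dots$ be the unfolded levels of all channels, and let $S_i=x_{i+1}-x_i$. The spacing distribution $P(S)$ is the weak limit of the distribution of $S_1,\dots,S_N$ as $N\to\infty$. We say that the spectrum has \emph{Poisson statistics} if, for every continuous $g:\mathbb R\to[0,1]$ of compact support,
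\be
\lim_{X\to\infty}\frac1X\int_0^XF(x)\,dx=\exp\Big(-\int g\Big),\qquad
F(x)=\prod_i\big[1-g(x_i-x)\big].
\label{pois}
\ee
The right-hand side is the generating functional of the Poisson process of unit density. Thus (\ref{pois}) says that the levels, seen from a random energy, converge in distribution to that process.

In particular, (\ref{pois}) determines the spacing distribution. Since $F$ is monotone in $g$, we may take for $g$ the indicator of $[0,s]$. This gives $N^{-1}\sum_{i\le N}\max(S_i-s,0)\to e^{-s}$. Both sides are convex in $s$, so their derivatives converge as well, and
\be
P(S)=e^{-S}.
\label{exp}
\ee

The correction to the potential is chosen as follows. Let $\varphi$ be a smooth function which is positive on $(0,1)$ and zero elsewhere. Let $\omega_1,\omega_2,\dots$ be independent and uniform on $[-1,1]$, and put
\be
W(r)=\varepsilon\,r^\gamma\sum_{j\ge1}\omega_j\,\varphi(\ln^3r-j).
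\label{W}
\ee
We call the interval $j<\ln^3r<j+1$ the $j$th \emph{cell}. The function $W$ vanishes near the origin, and $W^{(m)}=O(\varepsilon r^{\gamma-m}\ln^{2m}r)$. For $\mu>\gamma$ it therefore ranges over a compact subset of ${\cal U}^\mu$, which shrinks to zero with $\varepsilon$. Our results are the following.

\medskip
{\bf (A)} \emph{Let $k/2-1<\gamma<\mu<k$, $\varepsilon>0$ and $U_0\in{\cal U}^\mu$. With probability one, $U=U_0+W$ has the following property: for all $\bar M>0$, $Z\ge0$ and $\lambda>0$ the spectrum of (\ref{sch}) has Poisson statistics, and $P(S)=e^{-S}$.}

{\bf (B)} \emph{If $k=2$ and $\mu<0$, then $P(S)=\delta(S)$ for every $U\in{\cal U}^\mu$ and all $\bar M,Z,\lambda$.}

{\bf (C)} \emph{For every $U\in{\cal U}^\mu$, $\mu<k$, and all $\bar M,Z,\lambda$, the spacings of a single channel, unfolded with its own smooth staircase $I_0(0)/h$, tend to one. Their distribution is $\delta(S-1)$.}
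\medskip

Statement (A) is the main result. Statement (B) shows that its threshold $k/2-1$ cannot be lowered for $k=2$. Statement (C) is the behaviour expected for one degree of freedom \cite{BT}, and we include it for comparison with Ref.~\cite{MKS}. We begin with these two simpler statements.

For (C), differentiation of (\ref{fixed}) gives $E\Phi'(E)=[T(0)+o(1)]/h$, while $E\,\partial_E[I_0(0)/h]=T(0)/h$. The increment of $\Phi$ between consecutive levels tends to one, and hence so does that of $I_0(0)/h$.

For (B), given $\delta>0$ we have $|U-Z/r|\le\delta+C_\delta/r^2$. The oscillator levels are $\Omega(2n+l+\frac32)$ with $\Omega=(2\lambda/\bar M)^{1/2}$. A term $\pm C_\delta/r^2$ only replaces $l+\frac12$ by $[(l+\frac12)^2\pm2\bar MC_\delta]^{1/2}$. By the min-max principle, all levels with $l\ge l_0(\delta)$ lie within $2\delta$ of an oscillator level. The channels $l<l_0$ contain $o(N)$ of the first $N$ levels. The others lie in $O(N^{1/2})$ clusters of total unfolded length $O(\delta N)$. Thus at most $O(\delta N/s)+o(N)$ spacings exceed $s$, and $\delta$ is arbitrary.

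\medskip
We now prove (A). Fix $g$ supported in $[-s,s]$, a small $\eta>0$, and $0<\delta\le1$. Let $\langle\,\cdot\,\rangle$ denote the average over $X\le x\le(1+\delta)X$. The quantities $\rho$, $h$ and $L$ depend on $x$ through (\ref{scale}) and (\ref{weyl}). Put
\be
K=\ln^2X,\qquad A=\rho^{\gamma-k}K^{-1/2}.
\ee
For $y\asymp1$ a cell has length $\asymp1/K$ in the variable $y$, and $A$ will be the change of the action produced by one cell near a turning point. Since $h\asymp\rho^{-1-k/2}$, the assumption $\gamma>k/2-1$ gives
\be
h/A=O(X^{-c}).
\label{large}
\ee
All estimates below are for $X\to\infty$ and are uniform in $\omega$. Constants may depend on $\eta$, except those denoted by $C_0$.

\emph{Grouping the channels.} Fix a small $\theta>0$. At a given $x$, let the block $B_j$ consist of the channels with
$$
\eta\le L\le L_*-\eta,\qquad j+\theta\le\ln^3\big(\rho y_+(L)\big)\le j+1-\theta .
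$$
The blocks do not depend on $\omega$. On this range of $L$ we have $|y_+'(L)|\asymp1$. Hence each block has $O(1/(hK))$ channels, and only $O(K)$ consecutive values of $j$ occur as $x$ varies. For fixed $l$, both $L$ and $\rho y_+(L)$ are monotone in $x$, so the set of $x$ for which $l\in B_j$ is an interval.

Call a channel \emph{discarded} at $x$ if it lies in no block. Give each channel the weight $8hT(L)$. By (\ref{ints}) the total weight is $1+o(1)$. The restriction on $L$ discards a weight at most $C_0\eta+o(1)$, and the margins $\theta$ discard at most $C\theta+o(1)$. We choose $\theta=\theta(\eta)$ so small that
\be
\sum_{l\ {\rm discarded}}8hT(L)\le C_0\eta+o(1).
\label{disc}
\ee
For a channel in a block, and for a whole block, define
$$
Y_l=\sum_m g(t_m),\qquad G_j=\prod_{l\in B_j}(1-Y_l),\qquad
p_j=\sum_{l\in B_j}8hT(L)\int g .
$$
Consecutive $t_m$ are $\asymp1/h$ apart, so $0\le Y_l\le1$. The $p_j$ are not random and are $O(1/K)$. By (\ref{disc}),
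\be
\Big|\prod_j(1-p_j)-\exp\Big(-\int g\Big)\Big|\le C_0\eta+o(1).
\label{pp}
\ee

Let $\chi_l(x)$ be the number of unfolded levels of channel $l$ within $s+1$ of $x$. Properties (i) and (ii) show that $Y_l\le\chi_l$, and that the factor of $F$ coming from a channel in a block is $1-Y_l+o(1)\chi_l$. The factor coming from a discarded channel differs from one by at most $\chi_l$. By (\ref{dens}), for every subinterval $J$ of the averaging range,
\be
\int_J\chi_l\,dx\le(2s+2)\int_J8hT(L)\,dx+O(h^{\kappa-1}).
\label{chi}
\ee
Only $O(1/h)$ channels contribute, so $\langle\sum_l\chi_l\rangle=O(1)$. Each channel is discarded on a union of $O(K)$ intervals, and the errors in (\ref{chi}) for all these intervals add up to $O(Kh^{\kappa-2})=o(X)$. Together with (\ref{disc}) this gives
\be
\Big\langle\Big|F-\prod_jG_j\Big|\Big\rangle\le C_0\eta+o(1).
\label{red}
\ee
Applying (\ref{chi}) instead to the intervals on which $l\in B_j$, we obtain for every $\omega$
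\be
\Big\langle\sum_{l\in B_j}Y_l\Big\rangle\le C/K.
\label{incr}
\ee

\emph{The one-level estimate.} Let $l\in B_j$. The outer zero $\hat y$ of $q$ is $y_++O(h^{2\kappa})$, so it lies in cell $j$ for every $\omega$. Since $q<0$ beyond $\hat y$, the action $I(L)$, and with it $Y_l$, depends only on $\omega_1,\dots,\omega_j$. Put
$$
v_j(y)=\frac{\partial v}{\partial\omega_j}=\frac{\varepsilon(\rho y)^\gamma}{E}\,\varphi\big(\ln^3(\rho y)-j\big).
$$
On cell $j$ we have $q(y)=|q_0'(y_+)|(\hat y-y)(1+o(1))$ and $v_j'=O(\rho^{\gamma-k}K)$. Therefore
\be
\frac{\partial I}{\partial\omega_j}=-\frac1{2\pi}\int^{\hat y} v_j\,q^{-1/2}dy
=-\frac{1+o(1)}{2\pi|q_0'(y_+)|^{1/2}}\int^{y_+}\frac{v_j(y)\,dy}{(y_+-y)^{1/2}} .
\label{der}
\ee
The last integral does not depend on $\omega$. It is $\asymp A$, because $\varphi>0$ on $(0,1)$ and $y_+$ lies at a relative depth at least $\theta$ in the cell. Replacing $\hat y$ by $y_+$ in it caused an error $O(AKh^{2\kappa})=o(A)$.

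As a function of $I$, the quantity $Y_l$ is nonnegative and $h$-periodic, with mean $8hT\int g$. By (\ref{der}) and (\ref{large}), as $\omega_j$ runs over $[-1,1]$ the action passes through $\asymp A/h\to\infty$ periods at an asymptotically constant speed. Whatever the values of the other variables,
\be
\frac12\int_{-1}^1\sum_{l\in B_j}Y_l\,d\omega_j=p_j+o(1/K).
\label{one}
\ee

\emph{The two-level estimate.} We next show that two channels of the same block rarely contribute together. Let $l<l'$ belong to $B_j$, and put
$$
d=L'^2-L^2\asymp h(l'-l),\qquad \Gamma=I(L')-I(L).
$$
Note that $d=O(1/K)$. By (\ref{rule}), $Y_lY_{l'}\ne0$ requires
\be
I(L)\in h(\mathbb Z+\tfrac12)+O(h^2),\qquad \Gamma\in h\mathbb Z+O(h^2).
\label{both}
\ee
Write $q_L$ and $q_{L'}$ for the two functions $q$, and let $f=y^2q_{L'}$, so that $y^2q_L=f+d$. For each fixed $i\ge2$ and large $X$, cell $j-i$ lies inside both allowed regions. On it $f\asymp i/K$, and
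\be
q_{L'}^{-1/2}-q_L^{-1/2}=R\,q_L^{-1/2},\qquad R=(1+d/f)^{1/2}-1\asymp dK/i ,
\label{R}
\ee
with constants independent of $i$. We can therefore fix an integer $i_0>2$ such that all values of $R$ on cell $j-i_0$ are less than half of its smallest value on cell $j-2$.

Freeze all variables except $\omega_{j-2}$ and $\omega_{j-i_0}$. Let $\xi_1$ and $\xi_2$ be the contributions of these two cells to the integral $I(L)$. Each is a monotone function of its own variable, with a derivative of modulus $\asymp\rho^{\gamma-k}K^{-1}K^{1/2}=A$. Hence $(\xi_1,\xi_2)$ has a density $O(A^{-2})$ on a rectangle with sides $O(A)$. Since the cells are disjoint,
$$
I(L)=\xi_1+\xi_2+{\rm const},\qquad \Gamma=\Gamma_1(\xi_1)+\Gamma_2(\xi_2)+{\rm const}.
$$
By (\ref{R}), $\Gamma_1'$ is the average of $R$ over cell $j-2$ with the positive weight $v_{j-2}\,q_L^{-1/2}$, and $\Gamma_2'$ is the corresponding average over cell $j-i_0$. At fixed $\xi_1+\xi_2$ we thus have
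$$
\partial\Gamma/\partial\xi_1=\Gamma_1'-\Gamma_2'\asymp dK .
$$

The first condition in (\ref{both}) confines $\xi_1+\xi_2$ to $O(A/h)$ intervals of length $O(h^2)$. For each value of this sum, the second confines $\xi_1$ to $O(1+AdK/h)$ intervals of length $O(h^2/(dK))$. The probability of (\ref{both}) is consequently at most
$$
\frac{C}{A^2}\,Ah\Big(Ah+\frac{h^2}{dK}\Big)\le Ch^2\Big(1+\frac1{AK(l'-l)}\Big).
$$
We sum this over the pairs in a block of $O(1/(hK))$ channels and use (\ref{large}). For $Q_j=\sum_{l<l'\in B_j}Y_lY_{l'}$ the result is
\be
\frac14\int_{-1}^1\!\int_{-1}^1Q_j\,d\omega_{j-2}\,d\omega_{j-i_0}
\le\frac{C}{K^2}\Big(1+\frac hA\ln X\Big)=O(K^{-2}).
\label{two}
\ee

\emph{Combining the blocks.} We use the telescoping identity
\be
\Big\langle\prod_jG_j-\prod_j(1-p_j)\Big\rangle=\sum_jD_j,\qquad
D_j=\big\langle\Pi_j\,(G_j-1+p_j)\big\rangle ,
\label{tel}
\ee
where $\Pi_j=\prod_{i<j}G_i\prod_{i>j}(1-p_i)$. The factor $\Pi_j$ lies in $[0,1]$ and depends only on $\omega_1,\dots,\omega_{j-1}$. The term $D_j$ depends only on $\omega_1,\dots,\omega_j$. Since $0\le Y_l\le1$,
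\be
0\le1-G_j\le\sum_{l\in B_j}Y_l,\qquad 0\le G_j-1+\sum_{l\in B_j}Y_l\le Q_j .
\label{bonf}
\ee
The first of these bounds and (\ref{incr}) give $|D_j|\le C/K$ for every $\omega$. Now write
$$
G_j-1+p_j=\Big(p_j-\sum_{l\in B_j}Y_l\Big)+\Big(G_j-1+\sum_{l\in B_j}Y_l\Big).
$$
Apply (\ref{one}) to the first bracket, and (\ref{bonf}) and (\ref{two}) to the second. This shows that the conditional expectation satisfies
$$
\bar D_j={\bf E}\,(D_j\,|\,\omega_1,\dots,\omega_{j-i_0-1})=o(1/K),
$$
so that $\sum_j\bar D_j=o(1)$.

When $j$ runs over one residue class modulo $i_0+1$, the variables $D_j-\bar D_j$ are martingale differences. Azuma's inequality \cite{Azuma} states that a sum of $n$ martingale differences, each bounded by $b$, exceeds $t$ in modulus with probability at most $2\exp[-t^2/(2nb^2)]$. We apply it to each class, with $n=O(K)$, $b=O(1/K)$ and $t=\eta/(i_0+1)$. Combined with (\ref{pp}), (\ref{red}) and (\ref{tel}), it gives for large $X$
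\be
{\rm Prob}\Big\{\Big|\langle F\rangle-\exp\Big(-\int g\Big)\Big|>C_0\eta\Big\}\le C\exp(-c\ln^2X).
\label{conc}
\ee

\emph{All masses and couplings.} The bound (\ref{conc}) decreases faster than any power of $X$, which allows us to treat all parameters at once. Cover a compact box of values of $(\bar M,Z,\lambda)$ by a grid of mesh $X^{-2}$, with $O(X^6)$ points. As quadratic forms, $-\triangle$, $1/r$ and $r^k$ are bounded by a multiple of $H+C$, where $H$ is the Hamiltonian in (\ref{sch}). By the min-max principle, a change of the parameters by $O(X^{-2})$ moves $E_{nl}$ by $O(X^{-2})(1+|E_{nl}|)$. The $O(X)$ relevant unfolded levels then move by $O(1/X)$. As $g$ is uniformly continuous, $\langle F\rangle$ changes by $o(1)$.

The sum of $X^6\exp(-c\ln^2X)$ over $X=(1+\delta)^\nu$, $\nu=1,2,\dots$, is finite. By the Borel--Cantelli lemma, applied to a sequence $\eta\to0$, we have $\langle F\rangle\to\exp(-\int g)$ along these values of $X$, with probability one and uniformly in the box. The averaging intervals tile a half-line and $0\le F\le1$. Hence (\ref{pois}) holds along all $X$ up to an error $O(\delta)$, and we let $\delta\to0$ along a sequence.

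Finally, we take countably many boxes exhausting the parameter space, and all piecewise linear $g$ with rational vertices. Monotonicity of $F$ in $g$ extends (\ref{pois}) to every admissible $g$. This completes the proof of (A).

\medskip
Statement (A) holds for almost every $U$ in the standard infinite-dimensional sense. A Borel set is called prevalent if some compactly supported probability measure gives measure one to each of its translates \cite{HSY}. Consider the set of $U$ for which (\ref{pois}) holds, locally uniformly in $(\bar M,Z,\lambda)$, for our countable family of $g$. It is Borel, because the averages of $F$ are continuous in $U$ and in the parameters. Since $U_0$ was arbitrary, the distribution of $W$ shows that this set is prevalent in ${\cal U}^\mu$, and in particular dense.

For the Coulomb plus linear potential one may take $U_0=0$ and $\gamma=-\frac14$. The correction then vanishes at infinity with all its derivatives, and moves no level by more than $\varepsilon\max\varphi$. The same correction serves charmonium and bottomonium at every string tension. Only $O(\ln^3X)$ of the $\omega_j$ belong to the region classically accessible to the first $X$ levels, and by (C) each channel stays rigid. The Poisson law therefore comes from the relative phases of the channels, as in the picture of Berry and Tabor, and not from Anderson localization.

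We can now compare with Ref.~\cite{MKS}, where $U=0$ and $l$ is fixed. By (C) the limiting distribution in that setting is $\delta(S-1)$ for every $\lambda$ and for both flavors. The reported transition from GOE to Poisson is thus not a property of the limiting statistics of (\ref{sch}). The analogy drawn there with an atom in a magnetic field does not apply. The diamagnetic term is proportional to $r^2\sin^2\vartheta$ and breaks spherical symmetry, whereas $\lambda r^2$ preserves it and leaves the classical motion integrable.

\section{Conclusions}

We have proved that, for almost every smooth central correction of order $r^\mu$ with $k/2-1<\mu<k$, the levels of the Coulomb plus confining potential converge to the Poisson process and have the spacing distribution $e^{-S}$. This holds at once for all quark masses, Coulomb couplings and confinement strengths. It gives the full Berry--Tabor law for Schr\"odinger operators, where earlier theorems gave finitely many correlation functions or concerned non-smooth lattice-point models. A single orbital momentum gives $\delta(S-1)$, and the uncorrected Coulomb plus oscillator potential with all orbital momenta gives $\delta(S)$. None of these limits depends on $\lambda$ or on the quark mass.

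The results are asymptotic, and we have not estimated how many levels are needed to observe them. They concern the potential model and not the few measured quarkonium states. Statement (A) gives convergence in distribution and does not assert convergence of the correlation functions. Unlike the pair-correlation theorems of Refs.~\cite{EMM,Marklof,KMW,Lutsko}, it does not identify an individual Hamiltonian for which the law holds. In particular, the spacing distribution for $k=1$ and exactly $U=0$, with all orbital momenta included, remains an open problem.

\end{document}
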